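# Local laws and universality for random kernel matrices with polynomial scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inner-product kernel matrices built from $n\asymp p^\ell$ uniform points on the sphere or the discrete cube in dimension $p$, for any $\ell>0$. We prove an optimal local law, GOE statistics at every fixed bulk energy, and the Tracy–Widom law at the outer soft edges. On the sphere the kernel may be discontinuous. The results apply to dense random geometric graphs and to the smallest singular value of a matrix of random tensor powers.

## 1. Introduction

Let $x_1,\dots,x_n\in\mathbb R^p$ be independent random vectors, and consider
$$H_{ij}=\frac{\mathbf 1_{i\ne j}}{\sqrt n}\,k\Big(\frac{x_i\cdot x_j}{\sqrt p}\Big),\qquad n/p^\ell\to\gamma\in(0,\infty).\tag{1}$$

### Previous results

The limiting spectral distribution was found for $\ell=1$ by Cheng and Singer [1] and Do and Vu [2]. For general $\ell$ it is due to Lu and Yau [3] and Dubova, Lu, McKenna and Yau [4].

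Fan and Montanari [5] proved convergence of the norm for $\ell=1$ and odd $k$. Kogan, Nandy and Huang [6] proved it for all integers $\ell$, for analytic kernels on the cube, after removing a low-rank part. They also found the limits of the extreme eigenvalues for random tensors.

These are laws of large numbers. Cheng and Singer [1, §5] raised the questions of the law of the largest eigenvalue and of the eigenvalue spacings. To my knowledge, both have remained open for nonlinear $k$ in (1), even for $\ell=1$.

The closest local results concern sample covariance matrices whose columns $\phi$ have dependent coordinates. There one has local laws [7, 8] and the Tracy–Widom law [9], assuming that $\phi^TA\phi$ concentrates on the scale $\|A\|_{\rm HS}$. This assumption fails by a power of $p$ for tensor features. For example, for the monomials of degree $\ell\ge2$ on the cube one can have $\phi^TA\phi=\binom{p-2}{\ell-1}x(1)x(2)$ with $\|A\|_{\rm HS}^2=\binom{p-2}{\ell-1}$.

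### Setting

Fix a real number $\ell>0$ and a real kernel $k$. We treat two cases.

* **(S)** The $x_i$ are uniform on $\sqrt p\,S^{p-1}$. The function $k$ is $C^1$ outside a finite set, and $|k(t)|+|k'(t)|\le Ce^{C|t|}$.
* **(C)** The $x_i$ are uniform on $\{\pm1\}^p$, and $k$ is entire of exponential type.

In both cases one may add to $k$ a $p$-dependent polynomial of degree $<\ell$ with bounded coefficients.

Write $k(x,y)=k_x(y)=k(x\cdot y/\sqrt p)$. Let $V_d$ be the space of spherical harmonics, or Walsh polynomials, of degree $d$. Let $N_d$ be its dimension and $\Pi_d$ its projection kernel. Expand $k=\sum_d a_dN_d^{-1/2}\Pi_d$, and put
$$t_d=a_d\sqrt{n/N_d},\qquad h(\omega)=\sum_d\frac{a_d^2\,\omega}{1+t_d\omega},\qquad \mathsf z(\omega)=-\frac1\omega-h(\omega).\tag{2}$$
For $z\in\mathbb C_+$, let $m=m(z)$ be the unique solution in $\mathbb C_+$ of $\mathsf z(m)=z$. It depends on $n$.

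Let $\hat k_d$ be the normalized Hermite coefficients of $k$, and let $b=\sum_{d>\ell}\hat k_d^2$. Put $a=\hat k_\ell$ and $t=a\sqrt{\gamma\,\ell!}$ if $\ell$ is an integer, and $a=t=0$ otherwise. We assume $a^2+b>0$. Then $\mathsf z$ converges on $\mathbb C_+$ to
$$\mathsf z_\infty(\omega)=-\frac1\omega-\frac{a^2\omega}{1+t\omega}-b\omega .$$
The inverse $m_\infty$ of $\mathsf z_\infty$ is the Stieltjes transform of the limiting law of [3, 4]. The *bulk* is the set of $E$ at which $m_\infty(E+i0)$ is finite and non-real.

For the upper edge we assume:

* **(E)** We are not in the case $b=0$, $a<0$, $\gamma\,\ell!\ge1$, where the limiting support ends in an atom or a hard edge. Moreover, for each $d<\ell$, either $a_d=0$ for all $p$ or $a_d$ has a nonzero limit.

Under (E), $\mathsf z$ has a real critical point $m_+$ converging to the largest negative critical point of $\mathsf z_\infty$ (see §2.1). Put
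$$E_+=\mathsf z(m_+),\qquad c_+=(\mathsf z''(m_+)/2)^{1/3},\qquad N_+=\sum_{d<\ell:\ a_d>0}N_d .$$

### Results

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $H$. Set
$$G=(H-z)^{-1},\quad \hat m=\tfrac1n\operatorname{Tr}G,\quad \eta=\operatorname{Im}z,\quad \varrho=\operatorname{Im}m,\quad \Psi=\sqrt{\varrho/(n\eta)}.$$
We write $X\prec Y$ if $\mathbb P(|X|>n^\epsilon Y)\le n^{-D}$ for all $\epsilon,D>0$ and large $n$, uniformly in suppressed parameters.

**Theorem 1 (local law).** Let $\operatorname{Re}z$ lie in a compact subset of the bulk and $\eta\le1$, or assume (E) and let $|z-E_+|\le c$ for a small constant $c$. If $n\eta\varrho\ge n^{\epsilon_0}$ for a fixed $\epsilon_0>0$, then
$$|G_{ij}-m\delta_{ij}|\prec\Psi,\qquad |\hat m-m|\prec\frac1{n\eta}.$$

In particular, unit eigenvectors with eigenvalues in these regions have entries $\prec n^{-1/2}$.

**Theorem 2 (bulk universality).** For every fixed $E$ in the bulk, the point process $\{n\operatorname{Im}m(E)\,(\lambda_i-E)\}_i$ converges in law to the $\mathrm{Sine}_1$ process of intensity $1/\pi$.

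**Theorem 3 (edge universality).** Assume (E). The $N_+$ largest eigenvalues tend to $+\infty$. For every fixed $r$, the vector
$$\big(c_+^{-1}n^{2/3}(\lambda_{N_++i}-E_+)\big)_{1\le i\le r}$$
converges in law to the top $r$ points of the $\mathrm{Airy}_1$ process. In particular, $\lambda_{N_++1}$ has GOE Tracy–Widom fluctuations.

The lower edge is covered by replacing $k$ with $-k$.

**Examples.**

1. If the components of degree $<\ell$ are removed, as in [6], then $N_+=0$.
2. Take $k(t)=-t^\ell$ with $\ell\in\mathbb N$ and $\gamma\,\ell!<1$. The Gram matrix of the unit tensors $(x_i/\sqrt p)^{\otimes\ell}$ is $1-\sqrt{n/p^\ell}\,H$. Its smallest eigenvalue tends to $(1-\sqrt{\gamma\,\ell!})^2$ and has Tracy–Widom fluctuations of order $n^{-2/3}$.
3. For $k=\mathbf 1_{[\tau,\infty)}$ on the sphere, $\sqrt nH$ is the adjacency matrix of a random geometric graph. Theorem 2 holds for all $\tau$, and Theorem 3 for all but finitely many $\tau$.

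### Method

We add the points one at a time, replacing those not yet added by a continuum with a complex weight. This is a version of the method of characteristics [11, 12]; see [13] for a flow adapted to Erdős–Rényi graphs. Concentration of quadratic forms is replaced by a contraction estimate, Lemma 4.

The same flow shows that the overlaps of a new row with eigenvectors satisfy approximate Gaussian integration by parts. Here we use two-resolvent quantities in the spirit of [14], and the Malliavin–Stein identity [15]. This leads to loop equations, and we conclude with the following theorem from a recent preprint. Theorem 1 does not depend on it. Write $f[w,w']=(f(w)-f(w'))/(w-w')$.

**Theorem A (Bourgade–Huang [10]).** Let $\mathfrak s(w)=c_n+\sum_{i\le n}(y_i-w)^{-1}$, with $c_n\in\mathbb R$ and random real $y_i$. Let $V(w)=-1$, respectively $V(w)=w$. Suppose that for every $r\ge0$, locally uniformly in $w,w_1,\dots,w_r\notin\mathbb R$,
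$$\mathbb E\Big[\big(\mathfrak s(w)^2+\mathfrak s'(w)-V(w)\big)\prod_{l}\mathfrak s(w_l)+2\sum_l\partial_{w_l}\mathfrak s[w,w_l]\prod_{i\ne l}\mathfrak s(w_i)\Big]\to0 .\tag{3}$$
Then $\sum_i\delta_{y_i}$ converges in law, in the vague topology, to $\mathrm{Sine}_1$ of intensity $1/\pi$, respectively to $\mathrm{Airy}_1$.

### Conventions

Sections 2–7 treat case (S). Section 8 gives the changes for (C).

"W.o.p." means with probability at least $1-n^{-D}$ for every $D$. All quantities below have $L^q$ norms at most $C_qn^C$. Hence $\prec$-bounds can be integrated, and sets of measure $n^{-D}$ with $D$ large can be discarded from integrals. We do not display the resulting errors.

Each point carries $p$ independent uniform signs $\chi_1(x),\dots,\chi_p(x)$, which $k$ ignores. They are used only in §6. Integrals and $L^q$ norms refer to the law $\mu$ of such a marked point. Put $\langle f\rangle=\int f$ and $f^\circ=f-\langle f\rangle$. A deterministic function $f$ is *admissible* if $\|f\|_q\prec1$ for every $q$. We write $X^+=X$ and $X^-=\overline X$.

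Finally, $T$ is the integral operator with kernel $\sqrt n\,k$. It equals $t_d$ on $V_d$.

## 2. Preliminaries

### 2.1 The deterministic equation

Put $\beta=1-m^2h'(m)=m^2\mathsf z'(m)$. The imaginary part of $\mathsf z(m)=z$ gives
$$|m|^2\sum_d\frac{a_d^2}{|1+t_dm|^2}=1-\frac{|m|^2\eta}{\varrho}.\tag{4}$$
Thus $|m^2h'(m)|\le1$ and $\varrho\ge|m|^2\eta$. Call $z$ *regular* if $|z|+|m|+\|(1+mT)^{-1}\|\prec1$. In that case also $|m|^{-1}=|z+h(m)|\prec1$.

In the bulk, $m_\infty(E)$ is a non-real root of a real polynomial of degree at most three, so it is a simple root. By Rouché's theorem, $m$ extends analytically across compact subsets of the bulk. On the bulk domain of Theorem 1, $z$ is therefore regular and $\varrho\asymp|\beta|\asymp1$.

Now assume (E). The function $\omega^2\mathsf z_\infty'(\omega)=1-a^2\omega^2/(1+t\omega)^2-b\omega^2$ decreases strictly as $\omega$ moves left from $0$. It has a simple zero before any pole. For $|\omega|\ge n^{-o(1)}$, the terms of $h$ with $d<\ell$ are $O(n^{-c})$, as are their derivatives. So $m_+$ exists, $\mathsf z''(m_+)\asymp1$, and $\mathsf z$ increases on $[m_+,-n^{-o(1)}]$, where every $|1+t_d\omega|$ is bounded below. By uniqueness, $m$ is the corresponding inverse branch of $\mathsf z$.

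Hence every $z$ with $|z-E_+|\le c$ is regular, and
$$m=m_++c_+^{-3/2}\sqrt{z-E_+}+O(|z-E_+|),\qquad|\beta|\asymp|z-E_+|^{1/2}.\tag{5}$$
Likewise $z=E_++\kappa+i\eta$ is regular if $0<\kappa\le n^{o(1)}$ and $\eta\le n^{-\epsilon}\kappa$. There, up to factors $n^{o(1)}$,
$$\varrho\asymp\eta/\sqrt\kappa,\qquad|\beta|\asymp\sqrt\kappa,\qquad|m'''|\lesssim\kappa^{-5/2}.\tag{6}$$

### 2.2 Analysis on the sphere

Let $\Delta$ be the Laplacian, and let $\partial_b$ denote derivatives along an orthonormal tangent frame. We use three standard facts [18, 19], for $q\ge2$:

* the Poincaré inequality $\|f^\circ\|_2^2\le2\|\nabla f\|_2^2$;
* hypercontractivity, $\|f\|_q\le(q-1)^{d/2}\|f\|_2$ on $V_d$;
* the gradient bound $|\nabla e^{t\Delta}f|^2\le c(e^{2ct}-1)^{-1}e^{t\Delta}|f|^2$, where $c=1-2/p$.

Put $k^\theta=e^{\theta^2\Delta}k$ for $\theta\le1$. Then
$$\|\nabla k^\theta_x\|_q\lesssim\theta^{-1},\qquad\|\nabla\Delta^{-1}f^\circ\|_q\lesssim\|f\|_q,\qquad\|k_x-k_x^\theta\|_2\lesssim\theta^{1/2}.\tag{7}$$
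The first two follow from the gradient bound. For the third, interpolate $k$ linearly across its jumps on intervals of length $\theta$. This changes $k_x$ by $O(\theta^{1/2})$ in $L^2$ and leaves a gradient of $L^2$ norm $O(\theta^{-1/2})$.

Suppose $F(x,y)$ depends only on $x\cdot y$. Then $\nabla_xF$ is a function of $x\cdot y$ times the unit tangent vector at $x$ pointing towards $y$. For $y\sim\mu$, this vector is uniform and independent of $x\cdot y$. This gives:

**(G)** If $|\nabla F_x|$ is admissible, then for each $x$ the functions $\sqrt p\,\partial_bF_x$ (derivative in $x$) are admissible, and their Gram matrix has norm $\prec1$.

Call a set of points *spread* if $|x_i\cdot x_{i'}|\le p^{2/3}$ for $i\neq i'$. The sample is spread w.o.p.

**Lemma 1.** For spread points, every $F=\sum_iv_ik_{x_i}+T\varphi$ satisfies $\|F\|_q\le C_q(\|F\|_2+\|\varphi\|_2)$.

*Proof.* Let $q$ be even and let $D$ be a large constant. Hypercontractivity bounds the part of $F$ of degree at most $D$. The part $T^{>D}$ of $T$ has $L^2\to L^2$ norm $O(\sqrt n\,p^{-D/2})$ and $L^2\to L^\infty$ norm $O(\sqrt n)$. So $\|T^{>D}\varphi\|_q\le\|\varphi\|_2$.

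It remains to compare the $L^q$ and $L^2$ norms of $\sum v_i\kappa_i$, where $\kappa_i=k_{x_i}^{>D}$. If $k$ is a polynomial, then $\kappa_i=0$. Otherwise $\|\kappa_i\|_2\asymp\|\kappa_i\|_q\asymp1$. We claim that $|\int\kappa_{i_1}\cdots\kappa_{i_l}|\le n^{-q}$ if $l\le q$ and $i_1$ occurs only once. Expanding the powers then shows that both norms are comparable to $\|v\|$.

Let $x=x_{i_1}$, and let $O$ be a uniform orthogonal map fixing $x_{i_2},\dots,x_{i_l}$. The integral is at most $C\|\mathbb E_Ok^{>D}_{Ox}\|_2$, and
$$\|\mathbb E_Ok_{Ox}^{>D}\|_2^2=\mathbb E_O\sum_{d>D}a_d^2\,Q_d(x\cdot Ox/p).$$
Here $Q_d$ is the Gegenbauer polynomial with $Q_d(1)=1$. Laplace's formula says $Q_d(t)=\mathbb E(t+i\vartheta\sqrt{1-t^2})^d$, where $\vartheta$ is a coordinate of a uniform point of $S^{p-2}$. So $|Q_d(t)|\le\mathbb E(t^2+\vartheta^2)^{D/2}$ for $d>D$. Since the points are spread, $x\cdot Ox/p$ has $L^D$ norm $O(p^{-1/2})$. The display is therefore $O(p^{-D/2})$, which proves the claim. ∎

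Taking $v=0$ shows that $(1+mT)^{-1}$ preserves admissibility when $z$ is regular.

### 2.3 Crude norm bounds

Let $H_j$ be the top left $j\times j$ block of $H$. Put $\Phi f=n^{-1/2}(f(x_i))_{i\le j}$ and $B=\Phi T$, so that $B^*v=\sum_iv_ik_{x_i}$. Superscripts $<$ and $\ge$ denote restriction to degrees $<\ell$ and $\ge\ell$.

**Lemma 2.** Let $n-2\le j\le n$. Then $\|B^\ge\|\prec\|k_x^\ge\|_2$, and this bound holds for any square-integrable inner-product kernel. W.o.p. $\|\Phi f\|\ge\|f\|_2/2$ for all $f$ of degree $<\ell$, and
$$H_j=\Phi^<T^<(\Phi^<)^*+H',\qquad\|H'\|\prec1.\tag{8}$$
For $|z|\prec1$, we have $\|T-B^*(H_j-z)^{-1}B\|\prec1/\eta$.

*Proof.* Write $\|X\|_{(q)}^q=\mathbb E\operatorname{Tr}X^q$. The matrix Rosenthal inequality [20] states that independent positive operators satisfy
$$\Big\|\sum X_i\Big\|_{(q)}\le C_q\Big\|\sum\mathbb EX_i\Big\|_{(q)}+C_q\Big(\sum\|X_i\|_{(q)}^q\Big)^{1/q}.$$
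Apply it to $(B^\ge)^*B^\ge=\sum_i k^\ge_{x_i}\otimes k_{x_i}^\ge$. The mean is at most $(T^\ge)^2$, which has norm $O(\|k_x^\ge\|_2^2)$ and trace $n\|k^\ge_x\|_2^2$. This bounds $B^\ge$.

Up to $o(1)$ times the identity, $H'$ is the matrix (1) for the kernel $k^\ge$. We decouple (compare [21]): this matrix is four times the average of its $J\times J^c$ blocks over uniform subsets $J$. Given $(x_i)_{i\notin J}$, the rows of a block are independent. Their norms have bounded moments, and their second moment matrix has norm at most $\|B^\ge\|^2/n$. Rosenthal's inequality gives (8). The lower bound on $\Phi^<$ is the matrix Chernoff bound [22], since $\sum_{d<\ell}N_d\le n^{1-c}$.

For the last claim, let $\|\varphi\|_2=1$, $v=(H_j-z)^{-1}B\varphi$ and $g=T\varphi-B^*v$. Then $\eta\|v\|^2=|\operatorname{Im}\int\bar\varphi g|\le\|g\|_2$. Also
$$g^\ge=T^\ge\varphi-(B^\ge)^*v,\qquad\Phi g^<=(H'-z)v-B^\ge\varphi .$$
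Hence $\|g\|_2\prec1+\|v\|\le1+(\|g\|_2/\eta)^{1/2}$. ∎

## 3. An interpolating resolvent

Fix $z\in\mathbb C_+$, $j\le n$ and $s\in\mathbb C_+\cup\{0\}$. For a function $f$, let $(v_f,r_f)\in\mathbb C^j\times L^2(\mu)$ solve
$$(H_j-z)v+sBr=\Phi f,\qquad B^*v+(1+sT)r=f.\tag{9}$$
For $s\ne0$, the operator acting on $(v,sr)$ is a real self-adjoint operator plus $\operatorname{diag}(-z,1/s)$. Its imaginary part is negative definite, so it is invertible. Define the symmetric bilinear form
$$S(f,g)=S_j(s;f,g)=\Phi g\cdot v_f+s\int g\,r_f .$$
It interpolates between a deterministic form and the resolvent:
$$S_0(s;f,g)=M_s(f,g):=s\int f(1+sT)^{-1}g,\qquad S_j(0;f,g)=\Phi f\cdot(H_j-z)^{-1}\Phi g .$$
The second equation in (9) reads
$$r_f(u)=f(u)-\sqrt n\,S(f,k_u),\tag{10}$$
which defines $r_f$ pointwise. Taking imaginary parts gives the Ward identity
$$\operatorname{Im}S(\bar f,f)=\eta\|v_f\|^2+\operatorname{Im}s\,\|r_f\|_2^2.\tag{11}$$

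Put $R(x,u)=R_x(u)=r_{k_x}(u)$, a symmetric kernel. The operator $\mathcal R$ with kernel $\sqrt nR$ satisfies $\mathcal R\varphi=r_{T\varphi}$. Applying (10) and (11) to $f=T\varphi$ gives $\|\mathcal R\|\le1/\operatorname{Im}s$. At $s=0$, $\mathcal R$ is the last operator in Lemma 2.

The solution $(v,r)$ of (9) at $s+\zeta$ with data $f$ is also the solution at $s$ with data $f-\zeta Tr$. Hence
$$r_f(s+\zeta)=(1+\zeta\mathcal R)^{-1}r_f,\qquad S(s+\zeta;f,g)=S(f,g)+\zeta\int r_f\,(1+\zeta\mathcal R)^{-1}r_g.\tag{12}$$
Put $\mathsf g(u)=-1/(z+S(k_u,k_u))$. By the Schur complement formula, adding the point $x_{j+1}=u$ has the effect
$$S(f,g)\mapsto S(f,g)+\tfrac1n\mathsf g(u)r_f(u)r_g(u),\qquad r_f\mapsto r_f-n^{-1/2}\mathsf g(u)r_f(u)R_u.\tag{13}$$

## 4. The flow

### 4.1 Characteristics

Fix a regular $z$. Let $\eta'=n^{-\epsilon}\eta$, and assume $n\eta'\varrho\ge n^\epsilon$. The function $\mathsf m(\omega)=-1/(z+h(\omega))$ is a bounded holomorphic self-map of $\mathbb C_+$ fixing $m$. For $s\in\mathbb C_+$, the map $\omega\mapsto s+\frac jn\mathsf m(\omega)$ has relatively compact image in $\mathbb C_+$. It therefore has a unique fixed point $\omega_j(s)$, holomorphic in $s$.

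The function $\omega_n$ extends holomorphically to $|s|\le n^{-\epsilon/2}\eta$, with $\omega_n(0)=m$. Indeed, its equation is solved by $\omega=m(z+\zeta)$ with $\zeta=s/(\omega(\omega-s))$, and this fixed-point problem maps the disc $|\zeta|<\eta/2$ strictly into itself. In particular, $\omega_n(s)$ stays within bounded hyperbolic distance of $m$.

A *characteristic* is a sequence $s_j=\omega-\frac jn\mathsf m$, where $\mathsf m=\mathsf m(\omega)$. Let $s_j^*$ be the one with $s_n^*=i\eta'$. Let $\mathbb B_j$ be the closed hyperbolic unit ball around $s_j^*$; it is a Euclidean disc.

Following characteristics backwards from time $j$ to time $i$ is the holomorphic self-map $s\mapsto s+\frac{j-i}n\mathsf m(\omega_j(s))$ of $\mathbb C_+$. By the Schwarz–Pick lemma, it maps $\mathbb B_j$ into $\mathbb B_i$.

For $\omega\in\mathbb B_0$, both $\omega$ and $\mathsf m$ are within bounded hyperbolic distance of $m$. So they have imaginary part $\asymp\varrho$ and modulus $\asymp|m|$. Also $\|(1+\omega T)^{-1}\|\prec1$, and hence $\operatorname{Im}M_\omega(\bar f,f)\prec\varrho\|f\|_2^2$.

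Define
$$\eta_j=\operatorname{Im}s_j^*,\qquad\mathcal N_j=n\eta_j\varrho,\qquad\Psi_j=\varrho\,\mathcal N_j^{-1/2},\qquad\varepsilon_j=(p^{-1}+\mathcal N_j^{-1/2})^{1/6}.$$
Then $\mathcal N_j\ge n^\epsilon$, $n\Psi_j^2=\varrho/\eta_j\gtrsim1$, and $1/(n\eta_j)=\Psi_j\mathcal N_j^{-1/2}$. Since $\eta_j-\eta_{j+1}\asymp\varrho/n$,
$$\sum_j\Psi_j^2\lesssim\log n.\tag{14}$$

**Proposition 3.** For admissible $f,g$, uniformly in $j\le n$,
$$\sup_{s\in\mathbb B_j}|S_j(s;f,g)-M_{\omega_j(s)}(f,g)|\prec\Psi_j .$$

In step $j$ of a characteristic we first move from $s_j$ to $s_{j+1}$ and then add $x_{j+1}$. During step $j$, the symbols $S,r_f,R,\mathcal R,\mathsf g$ refer to $j$ points and parameter $s_{j+1}$. Put $\mathcal K=(1+\mathsf m\mathcal R/n)^{-1}$, so that $\|\mathcal K-1\|\prec1/(n\eta_j)$. By (12) and (13),
$$S_{j+1}(s_{j+1};f,g)-S_j(s_j;f,g)=\frac1n(\mathsf g\,r_fr_g)(x_{j+1})-\frac{\mathsf m}n\int r_f\,\mathcal Kr_g.\tag{15}$$

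### 4.2 The contraction estimate

Let $\theta=\varepsilon_j^2$. Let $\mathcal F_{j,x}$ consist of the admissible functions $k_x$, $k_x^\theta$ and $\theta\sqrt p\,\partial_bk_x^\theta$ for all $b$. Let $\mathcal A^\pm$ be the operator with kernel $n^{-1}R(x,u)R^\pm(x,u)$. Its natural size is $\Psi_j^2$. The next lemma shows that it is much smaller modulo constants.

**Lemma 4.** Let $1\le\Lambda\le\mathcal N_j^{1/2}$. Suppose that in step $j$ we have $|S-M_\omega|\le\Lambda\Psi_j$ on $\mathcal F_{j,x}\times\mathcal F_{j,x}$, for all $x$ outside a set $\mathcal B$ of measure at most $n^{-D}$, with $D$ large. Then, uniformly in $\varphi$,
$$\|(\mathcal A^\pm\varphi)^\circ\|_2\prec\Lambda\varepsilon_j\Psi_j^2\|\varphi\|_2 .$$

*Proof.* Put $R_x^\theta=r_{k_x^\theta}$ and $w=n\Psi_j^2$. Let $x\notin\mathcal B$ and let $e$ be a unit tangent vector at $x$. By (11), (7) and (G),
$$\|R_x\|_2^2\prec w,\qquad\|R_x-R_x^\theta\|_2^2\prec(\theta+\Lambda\mathcal N_j^{-1/2})w,\qquad\|\partial_eR_x^\theta\|_2^2\prec\frac{\varrho+p\Lambda\Psi_j}{\theta^2p\,\eta_j}.$$
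In the last bound we used that a $p\times p$ matrix has norm at most $p$ times its largest entry. The last two right-hand sides are $O(\Lambda\varepsilon_j^2w)$.

The part of the kernel with $u\in\mathcal B$ has negligible Hilbert–Schmidt norm. So we may assume that $\varphi$ vanishes on $\mathcal B$. Put $\Phi_*(x)=\|(|R_x|+|R_x^\theta|)\varphi\|_2$. Since $R^\theta(\cdot,u)=e^{\theta^2\Delta}R_u$, we have $\|\Phi_*\|_2^2\prec w\|\varphi\|_2^2$.

Define $\mathcal A^\theta$ like $\mathcal A^\pm$, using $R^\theta$. For $x\notin\mathcal B$, Cauchy–Schwarz gives
$$|(\mathcal A^\pm-\mathcal A^\theta)\varphi(x)|+\sup_e|\partial_e\mathcal A^\theta\varphi(x)|\prec n^{-1}\Lambda\varepsilon_j\sqrt w\,\Phi_*(x).$$
Now apply the Poincaré inequality to $\mathcal A^\theta\varphi$. ∎

On constants we need a bound with the sharp coefficient. Suppose in addition that $\Lambda\le\mathcal N_j^{1/4}$. By (11) and the inequality $|\mathsf m|^2\operatorname{Im}h(\omega)\le\operatorname{Im}\mathsf m$,
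$$\frac{|\mathsf m|^2}n\iint|R|^2\le\alpha_j:=(1+n^{-\epsilon/5})\frac{\operatorname{Im}s_j-\operatorname{Im}s_{j+1}}{\operatorname{Im}s_{j+1}}.\tag{16}$$
We have $\prod_{i\le l<j}(1+\alpha_l)\lesssim\eta_i/\eta_j$. Gronwall's inequality therefore gives
$$y_j\le\frac K{\eta_j}+\sum_{i<j}\alpha_iy_i\ \text{ for all }j\quad\Longrightarrow\quad y_j\lesssim\frac{K\log n}{\eta_j}.\tag{17}$$

### 4.3 Proof of Proposition 3

We may take $f,g$ real. Choose $\delta>0$ with $\varepsilon_n\le n^{-3\delta}$, and fix a large $D$. Let $\mathcal B_j$ be the set of $x$ such that $|S_j(s)-M_{\omega_j(s)}|>n^\delta\Psi_j$ for some $s\in\mathbb B_j$ and some pair from $\mathcal F_{j,x}$.

Let $\tau$ be the first $j$ at which $\mu(\mathcal B_j)>n^{-D}$ or $x_1,\dots,x_j$ are not spread. The event that $x_{j+1}\notin\mathcal B_j$ for all $j<\tau$ has probability at least $1-n^{1-D}$. On this event we may insert $\mathbf 1_{x_{j+1}\notin\mathcal B_j}$ into the first term of (15). All martingales below are formed from these truncated terms and stopped at $\tau$.

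Fix a characteristic ending in one of the balls, and consider times $j\le\tau$. By (11) and (12), moving from $s_j$ to $s_{j+1}$ changes $S$ on $\mathcal F_{j,x}$ by $O_\prec(\Psi_j^2)$ when $x\notin\mathcal B_j$. So before time $\tau$, Lemma 4 and (16) apply with $\Lambda=2n^\delta$. Put
$$Z_j(x)=S_j(s_j;k_x,k_x)-h(\omega),\qquad\varphi_j=(\mathsf g-\mathsf m)\mathbf 1_{\mathcal B_j^c}.$$
Outside $\mathcal B_j$ we have $\varphi_j=\mathsf m^2Z_j+O_\prec(n^{2\delta}\Psi_j^2)$. In particular, $\|\varphi_j\|_\infty\prec n^\delta\Psi_j$.

*Step 1: a fixed pair $f,g$.* As long as $|S_i(s_i;f,f)-M_\omega(f,f)|\le\varrho$, (11) gives $\|r_f\|_2^2\prec n\Psi_i^2$. Since $f-r_f=B^*v_f+sTr_f$, Lemma 1 gives the same bound for every $\|r_f\|_q^2$.

The martingale differences in (15) thus have conditional $L^q$ norms $\prec\Psi_i^2$. Replacing $\mathcal K$ by $1$ costs $O_\prec(\Psi_i^3)$ per step. Burkholder's inequality and (14) give
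$$S_j(s_j;f,g)-M_\omega(f,g)=\sum_{i<j}\frac1n\int\varphi_i\,r_fr_g+O_\prec(\Psi_j),\qquad\Big|\frac1n\int\varphi_i\,r_fr_g\Big|\prec\Psi_i^2\|\varphi_i\|_2.\tag{18}$$
For $g=f$ the total is $\prec n^\delta\Psi_j$, which is smaller than $\varrho$ by a power of $n$. Stopping at the first failure of the proviso shows that w.o.p. it never fails. So (18) holds for all $j\le\tau$.

*Step 2: the fluctuation of $Z_j$.* Take $f=g=k_x$. The $i$th summand in (18) is $\mathcal A^+\varphi_i(x)$. By Lemma 4,
$$\|Z_j^\circ\|_2\prec\Psi_j+\sum_{i<j}n^{2\delta}\varepsilon_i\Psi_i^3\prec\Psi_j .$$

*Step 3: the mean of $Z_j$.* In step $i<\tau$, let $W(u)=\int R(x,u)^2dx=\partial_sS(k_u,k_u)$.

Consider the $L^2(du)$-valued holomorphic function $s\mapsto S_i(s;k_u,k_u)^\circ$. Its norm is at most $2n^\delta\Psi_i$ on the disc $\mathbb B_i$, and at most $n^C$ on the concentric disc of $1.1$ times the radius. By the three circles theorem, its norm is $O(n^\delta\Psi_i)$ on the disc of $1+1/\log n$ times the radius. Cauchy's estimate at $s_{i+1}$ gives $\|W^\circ\|_2\prec n^\delta\Psi_i/\eta_i$. Also $|W|\prec n\Psi_i^2$ outside $\mathcal B_i$.

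Integrate (15) over $x$, with $f=g=k_x$. The random term becomes $n^{-1}(\mathsf gW)(x_{i+1})$. After truncation it is $\prec\Psi_i^2\prec1/(n\eta_i)$, and its conditional standard deviation is $\prec n^\delta\Psi_i/(n\eta_i)$. By Freedman's inequality, the martingale part of $\langle Z_j\rangle$ is $\prec n^\delta/(n\eta_j)$.

The drift in step $i$ is
$$\frac1n\int\varphi_iW+O_\prec\Big(\frac{\Psi_i^2}{n\eta_i}\Big)=\frac{\mathsf m^2}n\langle W\rangle\langle Z_i\rangle+O_\prec\Big(\frac{n^{2\delta}\Psi_i^2}{n\eta_i}\Big).$$
By (16) and (17), $|\langle Z_j\rangle|\prec n^{2\delta}/(n\eta_j)\le\Psi_j$.

*Step 4: conclusion.* Steps 2 and 3 give $\|\varphi_i\|_2\prec\Psi_i$. Hence (18) is $\prec\Psi_j$ for all admissible $f,g$. A net of polynomial size makes this uniform over $\mathbb B_j$.

Apply this bound to the pairs from $\mathcal F_{j,x}$. By Fubini's theorem and Markov's inequality, $\mu(\mathcal B_j)\le n^{-D}$ for all $j\le\tau$. Thus $\tau>n$ outside an event of probability $O(n^{1-D})$. Since $D$ is arbitrary, the proposition follows. ∎

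## 5. The local law and the absence of outliers

Let $z$ be regular, with $n\eta\varrho\ge n^{\epsilon_0}$. We first show that for $n-2\le j\le n$ and admissible $f,g$,
$$S_j(0;f,g)=M_m(f,g)+O_\prec(\Psi).\tag{19}$$

Take $\epsilon<\epsilon_0/2$ in §4. By Lemma 2 and (12), w.o.p. the function $S_j(s;f,g)-M_{\omega_n(s)}(f,g)$ is holomorphic and bounded by $n^C$ on $|s|\le n^{-\epsilon/2}\eta$.

On the disc $|s-i\eta'|\le\eta'/4$, the Schwarz–Pick lemma gives
$$\omega_j(s)=\omega_n(s+O_\prec(1/n))=\omega_n(s)+O_\prec(\Psi_n^2).$$
So by Proposition 3 the function is $\prec\Psi_n$ on that disc. Expand it at $i\eta'$ to a fixed order $K$. Cauchy's estimates on the two discs bound its value at $0$ by $O_\prec(4^K\Psi_n+n^{C-K\epsilon/2})$. Taking $K$ large, and recalling that $\Psi_n=n^{\epsilon/2}\Psi$ with $\epsilon$ arbitrarily small, proves (19).

### Entries

Now set $s=0$, and let a superscript $(i)$ mean that $x_i$ is removed. By (10) and (19), $r_f(u)\prec\sqrt n\,\Psi$ for admissible $f$ and an independent point $u$. Schur's formula gives
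$$G_{ii}=-\frac1{z+S^{(i)}(k_{x_i},k_{x_i})},\qquad G_{ij}=-n^{-1/2}G_{ii}G_{jj}^{(i)}R^{(ij)}(x_i,x_j).$$
Hence $G_{ij}-m\delta_{ij}\prec\Psi$.

### The trace

Put $\tilde k_x=(1+mT)^{-1}k_x$ and $U=\int S_n(0;\tilde k_x,k_x)\,dx$. By (19), $U=mh'(m)+O_\prec(\Psi)$.

Insert $k(x,y)=\tilde k(x,y)+m\sqrt n\int\tilde k_xk_y$ into $1+z\hat m=\frac1n\sum_{i\ne j}H_{ij}G_{ji}$. Use $G_{ji}=-G_{ii}(G^{(i)}\Phi k_{x_i})_j$ and $m\int\tilde k_xk_x=h(m)$. This gives
$$1+z\hat m=-\frac1n\sum_iG_{ii}S^{(i)}(\tilde k_{x_i},k_{x_i})+mU-h(m)\hat m .$$
Since $z+h(m)=-1/m$, we obtain an identity valid for all $z\in\mathbb C_+$:
$$(\hat m-m)\Big(\frac1m-U\Big)=\frac1n\sum_iG_{ii}\big(S^{(i)}(\tilde k_{x_i},k_{x_i})-U\big).\tag{20}$$

Let $X=\hat m-m$ and $\mathcal D_i=S^{(i)}(\tilde k_{x_i},k_{x_i})-U^{(i)}$. Then $\mathcal D_i\prec\Psi$, and $\mathcal D_i$ has mean zero in $x_i$. By (13), $U-U^{(i)}\prec\Psi^2$. So (20) gives
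$$\beta X=\frac{m^2}n\sum_i\mathcal D_i+O_\prec(\Psi^2).$$

We use a recursive moment estimate, as in [16]. We have $\hat m-\hat m^{(i)}=n^{-1}\partial_z\log G_{ii}$, where $\hat m^{(i)}=n^{-1}\operatorname{Tr}G^{(i)}$. By Cauchy's estimate for $\log(G_{ii}/m)$, $X$ is within $O_\prec(\Psi/(n\eta))$ of a variable independent of $x_i$. Multiply the last display by $X^{q-1}\bar X^q$ and take expectations:
$$|\beta|\,\mathbb E|X|^{2q}\prec\Psi^2\,\mathbb E|X|^{2q-1}+\frac{\Psi^2}{n\eta}\,\mathbb E\Big(|X|+\frac\Psi{n\eta}\Big)^{2q-2}.$$
If $\varrho\prec|\beta|$, Hölder's inequality now gives
$$|\hat m-m|\prec\frac1{n\eta}\sqrt{\varrho/|\beta|}.\tag{21}$$
By §2.1, this completes the proof of Theorem 1. ∎

**Lemma 5.** Assume (E). W.o.p. the $N_+$ largest eigenvalues exceed $n^c$, and $\lambda_{N_++1}\le E_++O_\prec(n^{-2/3})$.

*Proof.* By Lemma 2, the first matrix on the right of (8) has exactly $N_+$ positive eigenvalues, each at least a positive power of $n$. Weyl's inequality gives the first claim, and also $\lambda_{N_++1}\le n^{o(1)}$.

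Let $E=E_++\kappa$ with $n^{-2/3+4\epsilon}\le\kappa\le n^{o(1)}$, and take $\eta=n^{\epsilon-1/2}\kappa^{1/4}$. By (6), $n\eta\varrho\ge n^\epsilon$ and $\varrho/|\beta|\prec n^{-2\epsilon}$. By (21) and Taylor's formula,
$$\sum_i\frac{3\eta^4}{((\lambda_i-E)^2+\eta^2)((\lambda_i-E)^2+4\eta^2)}=n\eta\operatorname{Im}\Big(\hat m(E+i\eta)-\tfrac12\hat m(E+2i\eta)\Big)\prec n^{-\epsilon}+\frac{n\eta^4}{\kappa^{5/2}}\le2n^{-\epsilon}.$$
So w.o.p. no eigenvalue lies within $\eta$ of $E$. Take a union bound over a net of values of $E$. ∎

## 6. Eigenvector overlaps

From now on $E$ is either a fixed bulk energy or $E_+$. Put $m_E=m(E)$. Let $\eta_0=1/(n\operatorname{Im}m_E)$ in the bulk and $\eta_0=c_+n^{-2/3}$ at the edge. Put $\Psi_0=1/(n\eta_0)$ and
$$\sigma(f,g)=\int f\,|1+m_ET|^{-2}g .$$
Greek indices label the eigenvalues $\lambda_\alpha$ and orthonormal real eigenvectors $\psi_\alpha$ of $H_{n-1}$, chosen independently of the marks. Define
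$$\xi_\alpha(f)=\sum_i\psi_\alpha(i)f(x_i),\qquad\xi_\alpha(u)=\xi_\alpha(k_u).$$
For a small $\delta>0$, let $I=\{\alpha:|\lambda_\alpha-E|\le n^{3\delta}\eta_0\}$. By §5 at $z=E+in^{3\delta}\eta_0$, both $|I|$ and $\max_{\alpha\in I}|\xi_\alpha(f)|$ are $\prec n^{O(\delta)}$ for admissible $f$.

The gain in the next proposition does not shrink with $\delta$. Put $c_0=\min(\frac1{6\ell},\frac1{36})$.

**Proposition 6.** Let $(f_b)_{b\le p}$ and $(g_b)_{b\le p}$ be admissible families whose Gram matrices have norm $\prec1$. Put $\sigma_0=\frac1p\sum_b\sigma(f_b,g_b)$. Then
$$\Big\|\max_{\alpha,\alpha'\in I}\Big|\frac1p\sum_b\xi_\alpha(f_b)\xi_{\alpha'}(g_b)-\sigma_0\delta_{\alpha\alpha'}\Big|\Big\|_{L^2(\mathbb P)}\le n^{-c_0+O(\delta)}.$$

*Proof.* We may assume the functions are real. Use §4 with $z=E+in^{3\delta}\eta_0$ and $\epsilon=\delta$, along the characteristic $s_j^*$. By Proposition 3 and Lemma 1, after discarding negligible sets we have in step $j$
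$$|R(x,u)|\prec\sqrt n\,\Psi_j,\qquad\|\mathsf g-\mathsf m\mathcal K\|_{L^2\to L^2}\prec\Psi_j .$$
Also, Lemma 4 and (16) hold with $\Lambda\prec1$.

List the $3p$ functions $f_b,g_b,\chi_b$. Let $\mathbf r$ be the vector of their functions $r_f$, and $\mathsf J$ the real positive semidefinite matrix of $\operatorname{Im}S$ on this list. Let $A$ be the coefficient matrix of the tensor $\frac1p\sum_b(f_b\otimes g_b-\sigma_0\chi_b\otimes\chi_b)$. Define
$$\mathcal L=\operatorname{Tr}(A^T\mathsf JA\mathsf J),\qquad Y_\pm(x,y)=\mathbf r(x)^TA\,\mathbf r^\pm(y),\qquad D_\pm(x)=Y_\pm(x,x).$$
A subscript $j$ means evaluation at $(j,s_j^*)$. In this proof, $\|\cdot\|$ is the $L^2$ norm over the points and the probability space jointly. Put
$$w_j=n\Psi_j^2,\qquad d_j=\max_\pm\|D_{\pm,j}\|,\qquad\Upsilon^2=\max_j\frac{\mathbb E\mathcal L_j}{\varrho^2},\qquad\Xi=\max_j\frac{\varepsilon_jd_j}{w_j}.$$
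By (11) and (12), the matrix $\int\mathbf r\mathbf r^*$ and its conjugate are at most $C\mathsf J_j/\eta_j$. So $\|Y_\pm\|\lesssim w_j\Upsilon$ in step $j$. We shall show that $\Upsilon+\Xi\prec n^{-c_0}$.

*Evolution of $\mathcal L$.* By (15), the increment of $\mathsf J$ is the imaginary part of
$$\frac1n(\mathsf g\,\mathbf r\mathbf r^T)(x_{j+1})-\frac{\mathsf m}n\int\mathbf r(\mathcal K\mathbf r)^T .$$
This matrix has conditional mean $\frac1n\int\mathbf r\,((\mathsf g-\mathsf m\mathcal K)\mathbf r)^T$. So the terms of $\mathcal L_{j+1}-\mathcal L_j$ that are linear in the increment have conditional mean $\prec\Psi_j\mathcal L_j/(n\eta_j)$. On expanding, the quadratic term has mean $\prec n^{-2}\max_\pm(\|D_\pm\|^2+\|Y_\pm\|^2)$.

Since $\mathbf r_j=\mathbf r-\frac{\mathsf m}n\mathcal R\mathcal K\mathbf r$, we have $\|D_\pm-D_{\pm,j}\|\prec\Psi_j\|Y_\pm\|$. Therefore
$$\mathbb E\mathcal L_{j+1}-\mathbb E\mathcal L_j\prec\varrho^2\Psi_j^2\big(\mathcal N_j^{-1/2}\Upsilon^2+\Xi^2\big).$$
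Initially $\mathcal L_0\prec\varrho^2\|A\|_{\rm HS}^2\prec\varrho^2/p$. Summing with (14) gives
$$\Upsilon\prec p^{-1/2}+\Xi.\tag{22}$$

*Evolution of $D$.* Drop the subscript $\pm$ and let $u=x_{j+1}$. By (13),
$$D_{j+1}(x)-D(x)=-\frac{\mathsf g(u)R(x,u)Y(u,x)+\mathsf g^\pm(u)R^\pm(x,u)Y(x,u)}{\sqrt n}+\frac{(RR^\pm)(x,u)\,(\mathsf g\mathsf g^\pm D)(u)}n .$$
Likewise, $D_j-D$ is the $u$-integral of the first fraction, with its sign, and with $\mathsf g$ replaced by the operator $\mathsf m\mathcal K$, up to $O_\prec(\Psi_j^2\|Y\|)$. The two first-order terms thus cancel in conditional mean up to $O_\prec(\Psi_j^2\|Y\|)$. The martingale difference has norm $\prec\Psi_j\|Y\|+\Psi_j^2d_j$.

The kernel of $\mathcal A^\pm$ is symmetric, so Lemma 4 applies on both sides. Hence the conditional mean of the second fraction is $\alpha_{\pm,j}\langle D\rangle+O_\prec(\varepsilon_j\Psi_j^2\|D\|)$, where
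$$\alpha_{\pm,j}=\frac{\mathsf m\mathsf m^\pm}n\iint RR^\pm,\qquad|\alpha_{\pm,j}|\le\alpha_j .$$
Summing, and using orthogonality of martingale differences, we obtain in $L^2$
$$D_{\pm,j}=D_{\pm,0}+\sum_{i<j}\alpha_{\pm,i}\langle D_{\pm,i}\rangle+O_\prec\big(w_j(\Upsilon+\Xi)\big).\tag{23}$$

At time $0$ we have $r_f=(1+\omega T)^{-1}f$ and $|\omega-m_E|\le n^{-1/4}$. So $\|D_{\pm,0}\|\prec1$, and the choice of $\sigma_0$ gives $\langle D_{-,0}\rangle\prec n^{-1/4}$. At the edge $m_E$ is real, so the same holds for $\langle D_{+,0}\rangle$. In these cases we apply (17) to the spatial mean of (23).

For $D_+$ in the bulk, we show instead that $\sum_j|\alpha_{+,j}|=O(1)$. By Proposition 3 and Cauchy's estimate,
$$\iint R^2=\partial_sh(\omega_j(s))\big|_{s=s^*_{j+1}}+O_\prec(\Psi_j/\eta_j).$$
Here $\omega_j'=(1-\frac jn\mathsf m^2h')^{-1}$ is bounded, because $|m^2h'(m)|\le1$ and $|\beta|\asymp1$. So $|\alpha_{+,j}|\le C/n+O_\prec(\Psi_j^2\mathcal N_j^{-1/2})$, and the Gronwall factor is bounded.

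In all cases we get $d_j\prec1+w_j(n^{-1/4}+\Upsilon+\Xi)$. Now $\mathcal N_j=n\varrho^2/w_j\gtrsim n^{1/3}/w_j$ and $w_j\gtrsim1$, so $\varepsilon_j/w_j\lesssim n^{-c_0}$. Thus
$$\Xi\prec n^{-c_0}+\varepsilon_n(\Upsilon+\Xi).$$
Since $\varepsilon_n$ is at most a negative power of $n$, this and (22) give $\Upsilon+\Xi\prec n^{-c_0}$.

*Passing to eigenvectors.* Take $j=n-1$, where $|s|\asymp\operatorname{Im}s\le\eta$. Pair the first equation of (9) with $\psi_\alpha$:
$$n^{-1/2}\xi_\alpha(f)=(\lambda_\alpha-z)\,\psi_\alpha\cdot v_f+s\int\xi_\alpha(u)r_f(u)\,du .$$
By (11), w.o.p. $\xi_\alpha(f)^2\le n^{O(\delta)}\varrho^{-1}\operatorname{Im}S(f,f)$ for all real $f$ and all $\alpha\in I$. Let $\boldsymbol\xi_\alpha$ be the vector of values of $\xi_\alpha$ on our list. Then
$$|\boldsymbol\xi_\alpha^TA\boldsymbol\xi_{\alpha'}|\le n^{O(\delta)}\mathcal L_{n-1}^{1/2}/\varrho .$$
Finally, the marks are independent of the eigenvectors, so $\frac1p\sum_b\xi_\alpha(\chi_b)\xi_{\alpha'}(\chi_b)=\delta_{\alpha\alpha'}+O_\prec(p^{-1/2})$. ∎

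Call $z=E+\eta_0w$ *microscopic* if $|w|+|\operatorname{Im}w|^{-1}\le n^{o(1)}$. Fix a microscopic $z\in\mathbb C_+$ and define $\tilde k$ as in §5. Put
$$\tilde\xi_\alpha(u)=\xi_\alpha(\tilde k_u),\qquad\xi(u)=(\xi_\alpha(u))_{\alpha\in I},\qquad\sigma=\sigma(\tilde k_u,k_u)=\sum_d\frac{a_d^2}{(1+t_dm)|1+t_dm_E|^2}.$$

**Lemma 7 (Gaussian integration by parts).** Let $c_1=c_0/8$. There is an event $\Omega$, determined by $x_1,\dots,x_{n-1}$, of probability at least $1-n^{-c_1}$, on which the following holds. For every $\alpha\in I$ and every $\Theta:\mathbb R^I\to\mathbb C$ whose derivatives of order at most two are bounded by $(1+|\xi|)^C$,
$$\Big|\int\big[\tilde\xi_\alpha\Theta(\xi)-\sigma\,\partial_\alpha\Theta(\xi)\big]\,du\Big|\le n^{-c_1+O(\delta)}.$$

*Proof.* Let $\theta=n^{-c_0/4}$ and $\xi^\theta=e^{\theta^2\Delta}\xi$. Then $\|\xi-\xi^\theta\|_2\prec n^{O(\delta)}\theta^{1/2}$. For degrees $\ge\ell$ this follows from Lemma 2 applied to $k-k^\theta$. On lower degrees, $1-e^{\theta^2\Delta}=O(\theta^2)$. So we may replace $\xi$ by $\xi^\theta$.

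We may also replace $\tilde\xi_\alpha$ by $\tilde\xi_\alpha^\circ$, since $\langle\tilde\xi_\alpha\rangle=a_0(1+t_0m)^{-1}\xi_\alpha(1)\prec n^{-1/2+O(\delta)}$. Integration by parts on the sphere gives
$$\int\tilde\xi_\alpha^\circ\,\Theta(\xi^\theta)=\sum_{\alpha'\in I}\int\Gamma_{\alpha\alpha'}\,\partial_{\alpha'}\Theta(\xi^\theta),\qquad\Gamma_{\alpha\alpha'}=\nabla(-\Delta)^{-1}\tilde\xi_\alpha^\circ\cdot\nabla\xi_{\alpha'}^\theta .$$

For fixed $u$ we have $\theta\,\Gamma_{\alpha\alpha'}(u)=\frac1p\sum_b\xi_\alpha(f_b)\xi_{\alpha'}(g_b)$, where
$$f_b=\sqrt p\,\partial_b(-\Delta)^{-1}\tilde k_u^\circ,\qquad g_b=\theta\sqrt p\,\partial_bk_u^\theta .$$
By (7) and (G), Proposition 6 applies. By symmetry, $\sigma_0$ does not depend on $u$. Integrating by parts in $u$ gives $\sigma_0=\theta\,\sigma(\tilde k_u^\circ,k_u^\theta)=\theta(\sigma+O(\theta^{1/2}))$.

By Markov's inequality, with probability at least $1-n^{-c_0}$ all the functions $\Gamma_{\alpha\alpha'}-\sigma\delta_{\alpha\alpha'}$ have $L^2(du)$ norm at most $n^{-c_1+O(\delta)}$. ∎

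## 7. The loop equations

Put
$$\mathfrak s(w)=\frac{\hat m(E+\eta_0w)-\operatorname{Re}m_E}{\Psi_0}=\text{const}+\sum_i\frac1{(\lambda_i-E)/\eta_0-w}.$$

**Proposition 8.** For each $r$ there is $c>0$ such that the left side of (3) is $O(n^{-c})$, uniformly over microscopic $z=E+\eta_0w$ and $z_l=E+\eta_0w_l$. Here $V=-1$ in the bulk and $V(w)=w$ at the edge.

*Proof.* By conjugation we may assume $z\in\mathbb C_+$. Choose $\delta$ small in terms of $c_1$ and $r$. We write $u=x_n$, and a subscript $*$ refers to the first $n-1$ points. Thus
$$S_*(\zeta;f,g)=\frac1n\sum_\alpha\frac{\xi_\alpha(f)\xi_\alpha(g)}{\lambda_\alpha-\zeta},\qquad\hat m_*(\zeta)=\frac1n\sum_\alpha\frac1{\lambda_\alpha-\zeta}.$$
Put $Q(\zeta)=S_*(\zeta;k_u,k_u)$ and $\mathsf g(\zeta)=G_{nn}(\zeta)=-1/(\zeta+Q(\zeta))$.

*Step 1: localization.* For microscopic $\zeta$, the quantities $S_*-M_{m_E}$, $\hat m-m_E$, $\hat m_*-m_E$ and $\mathsf g-m_E$ are all $\prec\Psi_0$. To see this, compare with $\zeta'=E+in^\epsilon\eta_0$, where §5 applies, using
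$$\Big|\frac1{\lambda-\zeta}-\frac1{\lambda-\zeta'}\Big|\prec n^\epsilon\operatorname{Im}\frac1{\lambda-\zeta'},$$
and let $\epsilon$ be arbitrarily small.

Let $z'=E+in^\delta\eta_0$ and $\phi_\alpha(\zeta)=(\lambda_\alpha-\zeta)^{-1}-(\lambda_\alpha-z')^{-1}$. We claim that for admissible $f,g$,
$$\begin{aligned}S_*(\zeta;f,g)={}&M_{m_E}(f,g)+\sigma(f,g)\big(\hat m_*(\zeta)-m_E\big)\\&+\frac1n\sum_{\alpha\in I}\phi_\alpha(\zeta)\big[\xi_\alpha(f)\xi_\alpha(g)-\sigma(f,g)\big]+O_\prec(n^{-\delta/4}\Psi_0).\end{aligned}\tag{24}$$

First note that for $\zeta\in\mathbb C_+$ near $E$,
$$M_{m(\zeta)}(f,g)=M_{m_E}(f,g)+\sigma(f,g)(m(\zeta)-m_E)+O_\prec(|\zeta-E|).\tag{25}$$
In the bulk this holds because $m$ is Lipschitz. At the edge it is Taylor's formula, since $m_E$ is real.

Now (19), (25) and $\Psi(z')\lesssim n^{-\delta/4}\Psi_0$ give (24) at $\zeta=z'$. This is the same as (24) at any $\zeta$ with the sum taken over all $\alpha$. For $\alpha\notin I$ we have $|\phi_\alpha|\lesssim n^{-2\delta}\operatorname{Im}(\lambda_\alpha-E-in^{3\delta}\eta_0)^{-1}$. By (19), these terms contribute $\prec n^{-2\delta}n^{3\delta/2}\Psi_0$. This proves (24). By Cauchy's estimate it can be differentiated in $\zeta/\eta_0$.

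Write $\approx$ for equality up to $O_\prec(n^{-\delta/4}\Psi_0^2)$. We have $|\mathbf 1_{\alpha\in I}\phi_\alpha(\zeta)-(\lambda_\alpha-\zeta)^{-1}|\le2/|\lambda_\alpha-z'|$. Also $n^{-2}\sum_\alpha\xi_\alpha(u)^2|\lambda_\alpha-z'|^{-2}\prec\Psi(z')^2$. So by Cauchy–Schwarz,
$$\frac1{n^2}\sum_{\alpha\in I}\phi_\alpha(z)\phi_\alpha(\zeta)\xi_\alpha(u)^2\approx\frac{1+Q[z,\zeta]}n=\frac{\mathsf g[z,\zeta]}{n\,\mathsf g(z)\mathsf g(\zeta)}.\tag{26}$$

*Step 2: the exact identity.* Let $F=\prod_l\mathfrak s(w_l)$ and $\Theta=\mathsf g(z)F$. By (20) and exchangeability,
$$\mathbb E\big[(\hat m-m)(1/m-U)F\big]=\mathbb E[\mathcal D_n\Theta]-\mathbb E[(U-U_*)\Theta].\tag{27}$$
We have $\mathfrak s(w_l)=\mathfrak s_*(w_l)+\partial_{w_l}\log\mathsf g(z_l)$, and $\partial_{w_l}\log\mathsf g=\eta_0(1+Q')\mathsf g\prec\Psi_0$. So $\Theta-\Theta_*\prec\Psi_0$, where $\Theta_*=m\prod_l\mathfrak s_*(w_l)$. Since $\mathcal D_n$ has mean zero in $u$, we may replace $\mathcal D_n\Theta$ by $\mathcal D_n(\Theta-\Theta_*)$.

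Each integrand in (27) is then $\prec\Psi_0^2$, and so are the approximations below. The complement of $\Omega$ therefore contributes $\prec n^{-c_1}\Psi_0^2$, and we may work on $\Omega$.

*Step 3: the terms containing $U$.* Lemma 7 with a linear function gives $\int\tilde\xi_\alpha\xi_{\alpha'}=\sigma\delta_{\alpha\alpha'}+O(n^{-c_1+O(\delta)})$. By (13),
$$U-U_*=\frac{\mathsf g(z)}n\int r_{\tilde k_x}(u)\,r_{k_x}(u)\,dx .$$

For $f=k_x$ or $\tilde k_x$, the quantities $n^{-1/2}f(u)$, $M_{m_E}(f,k_u)$ and $\sigma(f,k_u)$ are $O(n^{-1/2})$ in $L^2(dx)$, because $T(1+m_ET)^{-1}$ is bounded. So by (10) and (24), in $L^2(dx)$,
$$n^{-1/2}r_f(u)=-\frac1n\sum_{\alpha\in I}\phi_\alpha(z)\xi_\alpha(f)\xi_\alpha(u)+O_\prec(n^{-\delta/4}\Psi_0).$$
Together with (26), this gives
$$U-U_*\approx\frac\sigma n\,\frac{\mathsf g'(z)}{\mathsf g(z)}=\sigma(\hat m-\hat m_*).\tag{28}$$
Integrate (24) for the pair $(\tilde k_x,k_x)$ over $x$. Using (25) and (28), we get
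$$1/m-U=\beta/m-\sigma(\hat m-m)+O_\prec(n^{-\delta/4}\Psi_0).$$

Next we compute $\beta/m$. At a real bulk energy, (4) and the identity
$$\frac{m-\bar m}{|1+t_dm|^2}=\frac m{1+t_dm}-\frac{\bar m}{1+t_d\bar m}$$
give $\sigma(m-\bar m)=-\beta/m$. At the edge, $\mathsf z'(m_+)=0$ gives $m_+\mathsf z''(m_+)=-2\sum_da_d^2(1+t_dm_+)^{-3}$, and we expand $\beta/m=m\,\mathsf z'(m)$ around $m_+$. In both cases $|\sigma|\asymp1$ and
$$\beta/m=-2\sigma(m-\operatorname{Re}m_E)+O(n^{-1/4}\Psi_0).$$
By the choice of $\eta_0$, we also have $(m-\operatorname{Re}m_E)^2\approx\Psi_0^2V(w)$. Therefore
$$(\hat m-m)(1/m-U)\approx-\sigma\Psi_0^2\big(\mathfrak s(w)^2-V(w)\big).\tag{29}$$

*Step 4: the term containing $\mathcal D_n$.* By (24) and its integral over $u$,
$$\mathcal D_n=\frac1n\sum_{\alpha\in I}\phi_\alpha(z)\big(\tilde\xi_\alpha(u)\xi_\alpha(u)-\sigma\big)+O_\prec(n^{-\delta/4}\Psi_0).$$

Given the first $n-1$ points, $\Theta$ is a rational function of finitely many values of $Q$ and $\eta_0Q'$. Replace $Q$ by the main part of (24). Also replace $x\mapsto1/x$ in the formula for $\mathsf g$ by a smooth function that agrees with it for $|x|\ge n^{-\delta/8}$. Since $\mathsf g\prec1$, this cutoff is w.o.p. inactive.

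These replacements change $\Theta$ by $O_\prec(n^{-\delta/4}\Psi_0)$. They turn $(\Theta-\Theta_*)/\Psi_0$ into a smooth function of $\xi\in\mathbb R^I$, whose derivatives of order at most two are bounded by $n^{O(\delta)}(1+|\xi|)^C$. Apply Lemma 7 to $\xi_\alpha(\Theta-\Theta_*)$:
$$\int\mathcal D_n(\Theta-\Theta_*)\,du\approx\int\mathsf D\Theta\,du,\qquad\mathsf D=\frac\sigma n\sum_{\alpha\in I}\phi_\alpha(z)\,\xi_\alpha\partial_\alpha .$$

By (26),
$$\mathsf D\log\mathsf g(\zeta)=\mathsf g(\zeta)\,\mathsf DQ(\zeta)\approx\frac{2\sigma}n\,\frac{\mathsf g[z,\zeta]}{\mathsf g(z)}.$$
Apply the Leibniz rule to $\Theta$, and subtract the term given by (28). The right side of (27) becomes
$$\frac\sigma n\,\mathbb E\Big[\mathsf g'(z)F+2\sum_l\partial_{w_l}\mathsf g[z,z_l]\prod_{i\ne l}\mathfrak s(w_i)\Big]+O(n^{-c}\Psi_0^2).$$

This expression is linear in $\mathsf g=G_{nn}$, and all other factors are symmetric in the sample. By exchangeability we may replace $\mathsf g$ by $\hat m$. Since $\hat m[z,z_l]/n=\Psi_0^2\,\mathfrak s[w,w_l]$, comparison with (29) proves the proposition. ∎

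**Proof of Theorem 2.** Combine Proposition 8 with Theorem A. ∎

**Proof of Theorem 3.** Proposition 8 and Theorem A give vague convergence to $\mathrm{Airy}_1$. By Lemma 5, w.o.p. exactly $N_+$ rescaled eigenvalues exceed some deterministic $L_n=n^{o(1)}$ with $L_n\to\infty$. It remains to show that $[K,L_n]$ is unlikely to contain a rescaled eigenvalue when $K$ is large. We use the loop equations once more, in the manner of [17].

Let $w=x+i$ with $1\le x\le L_n$. Put $\mathfrak s=\mathfrak s(w)$ and $P=\mathfrak s^2-w$. Factoring $\mathfrak s^2-x$ gives
$$\max(|\mathfrak s|,\sqrt x)\operatorname{Im}\mathfrak s\le|P|+1 .$$
Also $|\mathfrak s'|$ and $|\partial_{w'}\mathfrak s[w,w']|$ are at most $\operatorname{Im}\mathfrak s$ for $w'\in\{w,\bar w\}$. By linearity, Proposition 8 applies with the product replaced by $P\bar P^2$. It gives
$$\mathbb E|P|^4\le C\,\mathbb E(1+|P|)^{7/2}+o(1).$$
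So $\mathbb E|P|^4\le C$, uniformly in $x$.

A point in $[x,x+1]$ forces $\operatorname{Im}\mathfrak s\ge1/2$, and hence $|P|+1\ge\sqrt x/2$. This has probability $O(x^{-2})$. Summing over integers $x\ge K$ gives $O(1/K)$, as required. ∎

## 8. The cube

In case (C), let $\partial_bf(x)=\frac12(f(x)-f(x^b))$, where $x^b$ is $x$ with coordinate $b$ flipped. Let $\Delta=-\sum_b\partial_b$. Integration by parts, the Poincaré inequality and hypercontractivity hold as in §2.2. No smoothing is needed: put $k^\theta=k$ and omit the prefactor $\theta$ from the gradient families. Four points need checking.

*Coefficients.* Cauchy's estimate gives $|k^{(d)}(t)|\le C^{d+1}e^{C|t|}$. A Walsh coefficient of order $d$ is, up to sign, an averaged $d$-fold difference of $k$. It is therefore at most $C^{d+1}p^{-d/2}$. Hence $|a_d|\le C^{d+1}/\sqrt{d!}$. In particular, $\sup_{d>\ell}|t_d|\to0$. So §2.1 is unchanged, and Lemma 2 holds for $k$, which is the only kernel for which it is now needed.

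*Lemma 1.* Take $D=\lfloor\log n/\sqrt{\log\log n}\rfloor$. Hypercontractivity up to degree $D$ costs a factor $n^{o(1)}$, while $\|k_x^{>D}\|_q\le n^{-K}$ for every $K$. So
$$\|F\|_q\prec\|F\|_2+\|\varphi\|_2+n^{-K}\|v\| .$$
Wherever the lemma is used, either $v=0$ or (11) gives $\|v\|\le n$. The extra term is thus negligible.

*Property (G).* It is needed only for $F=k$ and $F=\Delta^{-1}\tilde k^\circ$. Their coefficients $c_d$ satisfy the same factorial bound. The degree-$d$ part of $\sqrt p\,\partial_bF_x$ has norm $|c_d|\sqrt d$, so these functions are admissible by hypercontractivity. For a unit vector $e$,
$$\Big\|\sum_be_b\sqrt p\,\partial_bF_x\Big\|_2^2=p\sum_d|c_d|^2\,\mathbb E_{|J|=d}\Big|\sum_{b\in J}e_b\Big|^2\le\sum_dd^2|c_d|^2,$$
where $J$ is a uniform set of $d$ coordinates. This bounds the Gram matrix.

*Product and chain rules.* In Lemma 4, the discrete product rule has the extra term $-2\,\partial_bR\,\partial_bR^\pm$. By Lemma 1, its contribution to $\partial_b\mathcal A^\pm\varphi(x)$ is at most
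$$\tfrac2n\|\partial_bR_x\|_4^2\|\varphi\|_2\prec p^{-1}\Psi_j^2\|\varphi\|_2 .$$
So it adds $O_\prec(p^{-1/2}\Psi_j^2\|\varphi\|_2)$ to the gradient, which is allowed since $p^{-1/2}\le\varepsilon_j$.

In Lemma 7, each $\partial_b\xi_\alpha$ and each $\partial_b\Delta^{-1}\tilde\xi_\alpha^\circ$ is $\prec p^{-1/2}n^{O(\delta)}$ by (G). The error in the chain rule, summed over $b$, is therefore $\prec p^{-1/2}n^{O(\delta)}$.

The remaining arguments use only the independence of the points and the transitivity of the symmetry group. This proves Theorems 1–3 in case (C). ∎
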